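# Critical Liouville Brownian motion has purely singular continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $-H$ be the generator of critical ($\gamma=2$) Liouville Brownian motion, killed on leaving a bounded planar domain. We prove that almost surely the spectrum of $H$ is $[0,\infty)$ and is purely singular continuous. Thus critical Liouville quantum gravity has no eigenfunctions at all, whereas for every $\gamma<2$ the eigenfunctions form a basis. This answers Berestycki's question of whether the critical spectrum is continuous or discrete.

## 1. Introduction

Let $D\subset\mathbb R^2$ be a bounded domain. Let $G$ be its Dirichlet Green function, normalised by $-\Delta G(x,\cdot)=2\pi\delta_x$, and let $h$ be the Gaussian free field (GFF) with covariance $G$. The critical Liouville measure [DRSV1, DRSV2, JS, L] is
$$\mu(dx)=\lim_{\varepsilon\to0}\sqrt{\log(1/\varepsilon)}\;\varepsilon^2e^{2h_\varepsilon(x)}\,dx,\tag{1.1}$$
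where $h_\varepsilon$ is a mollification of $h$.

Rhodes and Vargas [RV] constructed critical Liouville Brownian motion, the time change of Brownian motion with Revuz measure $\mu$. When it is killed on leaving $D$, its Dirichlet form on $L^2(\mu)$ is $\frac12\int_D|\nabla u|^2dx$. The form domain consists of the quasi-continuous $u\in H^1_0(D)$ that lie in $L^2(\mu)$; see also [FOT, §6.2]. Let $H\ge0$ be the associated self-adjoint operator.

### Previous results

For $\gamma<2$, the generator of Liouville Brownian motion [B1, GRV] has compact resolvent [AK, MRVZ]. Berestycki and Wong [BW] proved a Weyl law for its eigenvalues. Their constant $1/(\pi(2-\gamma^2/2))$ diverges at $\gamma=2$, and they asked what happens there. The question appears as Problem 4.4 of [B2]:

> Does critical Liouville Brownian motion have a continuous or discrete spectrum? Does a Weyl law hold in this case?

The best previous result is due to Wong [W, Theorem 1.7]: almost surely $0$ lies in the essential spectrum of $H$, so the spectrum is not discrete. This leaves open both the location and the type of the spectrum in $(0,\infty)$. In particular, it does not exclude a basis of eigenfunctions.

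Andres and Hartung [AH] built a one-dimensional analogue of the process from the derivative martingale of branching Brownian motion. The Green function of a bounded interval is bounded, so the killed version of their process has discrete spectrum. The planar process behaves very differently.

### The result

**Theorem 1.** *For every bounded domain $D$, almost surely:*

1. *the spectrum of $H$ is $[0,\infty)$;*
2. *$H$ has no absolutely continuous spectrum;*
3. *$H$ has no eigenvalues.*

No regularity of $\partial D$ is assumed. Every nonempty open interval in $(0,\infty)$ has a spectral projection of infinite rank, so no Weyl law holds even after the bottom of the spectrum is removed.

The theorem also shows that waves do not equidistribute. They concentrate on sets of arbitrarily small Liouville measure.

**Corollary 2.** *Almost surely there are Borel sets $\Gamma_R\subset D$ with $\mu(D\setminus\Gamma_R)\to0$ as $R\to\infty$ such that, for every $R$ and every $u\in L^2(\mu)$,*
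$$\lim_{T\to\infty}\frac1T\int_0^T\!\!\int_{\Gamma_R}|e^{-itH}u|^2\,d\mu\,dt=0 .$$

### Outline

The following picture guides the proof. A disc of radius $e^{-n}$ and mass about $1/n$, surrounded by an almost massless annulus, acts as a Helmholtz resonator with frequency of order one. At criticality there are about $\sqrt n$ such discs at logarithmic scales comparable to $n$. One of them may therefore match a given frequency to within $n^{-1/2}$. It then amplifies an incoming wave by a factor $\sqrt n$, which contributes a quantity of order one to the squared $L^2(\mu)$ norm. This happens at infinitely many scales, so no solution is square integrable.

The effect is borderline, and so Section 4 needs estimates that are sharp up to constants. On the other hand, long chains of nested resonators are rare. Sections 2 and 3 use this to exclude absolutely continuous spectrum.

Several ideas come from earlier work. Trace-class decoupling is in the spirit of Simon and Spencer [SS]. The passage from almost every energy to all energies follows Simon and Wolff [SW], and the averaging lemma is similar to that of Combes and Hislop [CH]. The Bessel description of a typical point is from [DRSV1].

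### Conventions

$B(x,r)$ is a closed disc. Put $\ell(x)=1+|\log|x||$. We have $0\le G(x,y)\le\log(\operatorname{diam}D/|x-y|)\le C\ell(x-y)$. For a finite measure $\nu$ write
$$\Lambda_\nu(x)=\int\ell(x-y)^2\,\nu(dy),\qquad K_\nu f(x)=\int G(x,y)f(y)\,\nu(dy).$$
For $f\in L^2(\nu)$, the second integral converges absolutely wherever $\Lambda_\nu(x)<\infty$.

Some events below assert the existence of a function $\psi\in L^2(\nu)$ with given properties. They are projections of Borel conditions on the pair of measures $(\nu,\psi\nu)$, hence universally measurable. We complete all measures.

## 2. A deterministic criterion

For integers $t\ge0$ define the annuli
$$A_t(x)=\{y:e^{-t-1}<|y-x|\le e^{-t}\},\qquad A^*_t(x)=\{y:e^{-t-3}<|y-x|\le e^{-t+1}\}.$$
Let $\mathbf j=(j_1<\dots<j_p)$ be positive integers. Put $|\mathbf j|=j_1+\dots+j_p$ and $j_{p+1}=\infty$. Let $\mathcal A_\nu(T,b,\mathbf j)$ be the set of $x$ such that, for each $i\le p$, some integer $t_i\in[T^{j_i},T^{j_{i+1}})$ satisfies $\nu(A^*_{t_i}(x))\ge t_i^{-b}$.

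**Definition.** A finite non-atomic measure $\nu$ is *sparse* if, for all $b,\varepsilon>0$ and all $\mathbf j$,
$$\nu\big(\mathcal A_\nu(T,b,\mathbf j)\big)\le T^{\varepsilon-|\mathbf j|/2}\quad\text{for all large }T\in\{2,4,8,\dots\}.\tag{2.1}$$

If $\nu$ is sparse and $\nu'\le C\nu$, then $\nu'$ is sparse.

**Theorem 2.1.** *Let $\nu$ be a sparse measure on $D$. Then $\Lambda_\nu<\infty$ $\nu$-a.e. The operator $K_\nu$, with domain $\{f\in L^2(\nu):K_\nu f\in L^2(\nu)\}$, is self-adjoint and has no absolutely continuous spectrum. It has a core spanned by nonnegative functions.*

Write $1_AG1_B$ for the operator on $L^2(\nu)$ with kernel $1_A(x)G(x,y)1_B(y)$, and $\|\cdot\|_1$ for the trace norm. Put
$$\operatorname{cut}(S)=\|1_SG1_{D\setminus S}\|_1.$$
Multiplying by an indicator does not increase the trace norm. Hence $\operatorname{cut}(\bigcup S_i)\le\sum\operatorname{cut}(S_i)$.

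**Lemma 2.2.** *If $\operatorname{dist}(A,B)\ge\delta$, where $0<\delta\le1$, then $\|1_AG1_B\|_1\le C\log(3/\delta)\sqrt{\nu(A)\nu(B)}$.*

*Proof.* Let $\omega_x$ be the hitting distribution of $\partial B(x,\delta/3)$ for Brownian motion started at $x$ and killed on leaving $D$. For $x\in A$ and $y\in B$, two applications of the strong Markov property give
$$G(x,y)=\iint G\,d\omega_x\,d\omega_y.$$
This is the inner product of $\omega_x$ and $\omega_y$ in the Hilbert space defined by the Green energy. Since $\omega_x$ is dominated by the uniform probability on the circle, $\|\omega_x\|^2\le C\log(3/\delta)$.

The map $\Phi_A:v\mapsto1_A(x)\langle\omega_x,v\rangle$ into $L^2(\nu)$ therefore has squared Hilbert–Schmidt norm at most $C\log(3/\delta)\nu(A)$. Finally, $1_AG1_B=\Phi_A\Phi_B^*$. ∎

**Lemma 2.3.** *Let $0=j_0<j_1<\dots<j_p=125$ be integers, and let $\Sigma_i=j_0+\dots+j_i$. There is $q\in\{1,\dots,p\}$ such that $\Sigma_i+\Sigma_q\ge4j_i+5$ for all $0\le i<q$.*

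*Proof.* Otherwise each $q$ has some $i<q$ with $\Sigma_i+\Sigma_q\le4j_i+4$. Since $\Sigma_q\ge\Sigma_i+j_q$, this gives
$$j_q\le2j_i+4-2\Sigma_{i-1},\qquad\text{where }\Sigma_{-1}=0.$$
In particular $j_q\le2j_{q-1}+4$ for every $q$, so $j_i\le60$ for $i\le4$.

Now take $q=p$. If $i\le4$, we get $j_p\le124$. If $i\ge5$, then $2\Sigma_{i-1}\ge2j_{i-1}+12\ge j_i+8$, so $j_p\le j_i-4$. Both are impossible. ∎

**Proposition 2.4.** *Let $\nu$ be sparse. For all large dyadic $T$, with $n=T^{125}$, there is a Borel set $S_T$ that contains $\{x\in D:\nu(B(x,e^{-n-5}))\ge n^{-3}\}$ and satisfies $\nu(S_T)+\operatorname{cut}(S_T)\le CT^{-1/8}$.*

*Proof.* Put $\rho=e^{-n-5}$. Choose a maximal subset $F$ of $\{x\in D:\nu(B(x,\rho))\ge n^{-3}\}$ with mutual distances greater than $2\rho$. Then $|F|\le Cn^3$, and it suffices to cover the discs $B(z,2\rho)$ for $z\in F$.

Call an integer $t\in[T,n)$ *active* for $z$ if $\nu(A_t(z))\ge n^{-10}$. The *type* of $z$ is the set consisting of $125$ and all $j\in\{1,\dots,124\}$ such that $[T^j,T^{j+1})$ contains an active integer. The number of types is bounded. By subadditivity we may assume that all points of $F$ have the same type $j_1<\dots<j_p$. Let $d(y)=\operatorname{dist}(y,F)$, and define $j_0$ and $\Sigma_i$ as in Lemma 2.3.

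*Step 1: the mass near $F$.* We claim that
$$\nu\{d\le2\exp(-T^{j_i})\}\le T^{1/8-\Sigma_i/2},\qquad1\le i\le p.\tag{2.2}$$
Suppose $|y-z|\le2\exp(-T^{j_i})$ with $z\in F$, and let $t<T^{j_i}$ be active for $z$. If $|y-z|\le e^{-t-2}$, then $A_t(z)\subset A_t^*(y)$. Otherwise $e^{-t-2}<|y-z|\le2e^{-t-1}$, and then $B(z,\rho)\subset A^*_t(y)$. In both cases
$$\nu(A_t^*(y))\ge n^{-10}\ge t^{-1250}.$$

Moreover, the annuli $A_t^*(y)$ with $t\ge T^{j_i}$ cover $B(z,\rho)\setminus\{y\}$. Since $\sum_{t\ge T}t^{-1250}<n^{-3}$, one of them has mass at least $t^{-1250}$. Thus $y\in\mathcal A_\nu(T,1250,(j_1,\dots,j_i))$, and (2.2) follows from (2.1).

*Step 2: the choice of $S$.* Take $q$ from Lemma 2.3 and put $s=T^{j_q}$. For $r\in[e^{-s},2e^{-s}]$ and integers $l\ge2s$, let
$$S=\{d\le r\},\qquad C_l=\{e^{-l-1}<d-r\le e^{-l}\}.$$
The average of $\nu(C_l)$ over $r$ is at most $Ce^{s-l}\le Ce^{-l/2}$. We can therefore fix $r$ such that $\sum_le^{l/4}\nu(C_l)\le C$. The set $S$ covers the required discs, and $\nu(S)\le T^{1/8-\Sigma_q/2}\le T^{-3/8}$.

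*Step 3: the cut.* By Lemma 2.2, the collar $\bigcup C_l$ contributes at most $C\sum_{l\ge2s}le^{-l/8}\le CT^{-1}$ to $\operatorname{cut}(S)$. The rest of $D\setminus S$ is at distance at least $e^{-2s}$ from $S$. It is covered by the sets
$$N_0=\{d>e^{-T}\},\qquad N_i=\{\exp(-T^{j_i+1})<d\le\exp(-T^{j_i})\}\quad(1\le i<q),$$
together with the annuli $A_t(z)$ for which $z\in F$ and $t\in[T,n)$ is not active.

The inactive annuli have total mass at most $|F|n^{-9}\le Cn^{-6}$. They contribute at most $Cn\cdot n^{-3}$.

The part of $N_i\setminus S$ outside the collar is at distance at least $\exp(-2T^{j_i+1})$ from $S$. If $j_i+1=j_q$, this holds because the collar was removed. Otherwise it follows from the definition of $N_i$. By Lemma 2.2, (2.2) and Lemma 2.3, this part contributes at most
$$CT^{j_i+1}\,T^{1/8-(\Sigma_i+\Sigma_q)/4}\le CT^{-1/8}.\qquad∎$$

*Proof of Theorem 2.1.* Fix a large $m_0$. Put $S^{(m)}=\bigcup_{l\ge m}S_{2^l}$ for $m>m_0$, and $S^{(m_0)}=D$. Then
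$$\nu(S^{(m)})+\operatorname{cut}(S^{(m)})\le C2^{-m/8}.$$
So the sets $D_m=S^{(m)}\setminus S^{(m+1)}$ partition $D$ up to a null set.

For $x\in D_m$ we have $\nu(B(x,e^{-n-5}))<n^{-3}$ along the geometric sequence $n=2^{125l}$, $l>m$. Hence $\nu(B(x,e^{-t}))\le C_mt^{-3}$ for all $t\ge1$, and $\Lambda_\nu$ is bounded on $D_m$. Each block $1_{D_m}G1_{D_m}$ is therefore Hilbert–Schmidt. The direct sum $K_0$ of these blocks is self-adjoint with pure point spectrum.

The rest of the kernel defines the operator
$$K_1=\sum_m\big(1_{D_m}G1_{S^{(m+1)}}+1_{S^{(m+1)}}G1_{D_m}\big),$$
which is trace class. So for $f\in L^2(\nu)$, we have $K_\nu f\in L^2(\nu)$ exactly when $f\in\operatorname{dom}K_0$. Thus $K_\nu=K_0+K_1$ is self-adjoint. The $L^2$ functions supported on finitely many $D_m$ form a core.

By the Kato–Rosenblum theorem [RS, Theorem XI.8], a trace-class perturbation preserves the absolutely continuous part up to unitary equivalence. Hence $K_\nu$ has no absolutely continuous spectrum. ∎

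## 3. Critical chaos is sparse

### 3.1 A reference field

Fix a smooth, radial, radially non-increasing, positive definite function $k$, with $k(0)=1$ and support in $B(0,1/2)$. Let $X_t(x)$ be the centred Gaussian field with covariance
$$\mathbb E[X_s(x)X_t(y)]=\int_0^{s\wedge t}k(e^u(x-y))\,du .$$
Let $(\mathcal F_t)$ be its filtration and put $V_t(x)=2t-X_t(x)$. For $\beta>0$ let $Z_t^\beta(dx)=\Phi_t^\beta(x)\,dx$, where
$$\Phi^\beta_t(x)=(\beta+V_t(x))\,1\Big\{\min_{s\le t}V_s(x)>-\beta\Big\}\,e^{2t-2V_t(x)} .$$

We use the following known results.

* **[DRSV1]** On bounded sets, $Z_t^\beta$ is a uniformly integrable martingale converging to a measure $Z^\beta$. As $\beta\to\infty$, $Z^\beta$ increases to a non-atomic measure $M$ with full support. On each bounded set, almost surely $Z^\beta=M$ for all large $\beta$.
* **[DRSV2]** $M$ is the limit in probability of $\sqrt{\pi t/2}\,e^{2t-2V_t(x)}dx$. For bounded $B$ and $0<q<1$, we have $\mathbb E[M(B)^q]<\infty$.
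* **[JS, L]** Up to a constant factor, $M$ is the measure obtained by applying (1.1) to the field $X=\lim X_t$.

It follows that
$$M=e^{-2V_n}M^{(n)},\tag{3.1}$$
where $M^{(n)}$ is independent of $\mathcal F_n$ and $M^{(n)}(z+e^{-n}\,\cdot)$ is a copy of $M$ for each $z$. Also, the restrictions of $(M,Z^\beta)$ to two sets at distance at least $1$ are independent.

All spatial derivatives of positive order of $X_t(x+e^{-t}\,\cdot)$ have variance bounded uniformly in $t$. By Sobolev embedding,
$$\sup_{B(x,10e^{-t})}e^{-t}|\nabla V_t|\quad\text{has Gaussian tails, uniformly in $x$ and $t$.}\tag{3.2}$$

### 3.2 The measure seen from a typical point

Fix $x$ and write $V_t=V_t(x)$. For $y\ne x$ put
$$\tilde V(y)=\int_0^\infty k(e^u(y-x))\,dV_u=\int V_u\,\pi_y(du),$$
where
$$\pi_y(du)=(1-k(y-x))\,\delta_0(du)-\partial_uk(e^u(y-x))\,du.$$
This is a probability measure supported on $[0,\log_+(1/|y-x|)]$. For $y\in A_t^*(x)$,
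$$\pi_y\le C\varpi_t,\qquad\text{where }\ \varpi_t(du)=e^{-t}\delta_0(du)+e^{u-t}1_{[0,t+3]}(u)\,du.\tag{3.3}$$

A covariance computation shows that the field $X_t(y)-\int_0^tk(e^u(y-x))\,dX_u(x)$ is independent of $V$. The measure $\hat M=e^{2\tilde V}M$ on $\mathbb R^2\setminus\{x\}$ is a function of this field, so it too is independent of $V$.

By (3.1), on $A_t^*(x)$ we have $\hat M=e^{\zeta_t}M^{(t)}$, where
$$\zeta_t(y)=2(\tilde V(y)-V_t(x))+2(V_t(x)-V_t(y)).$$
By (3.2) and (3.3), $\sup_{A_t^*(x)}|\zeta_t|$ has Gaussian tails, uniformly in $t$. Hölder's inequality gives
$$\sup_t\mathbb E\big[\hat M(A_t^*(x))^{1/2}\big]<\infty.\tag{3.4}$$
Jensen's inequality and (3.3) give
$$M(A_t^*(x))^{1/2}\le C\,\hat M(A_t^*(x))^{1/2}\int e^{-V_u}\,\varpi_t(du).\tag{3.5}$$

Under a new law $P^\beta$, let $\beta+V$ be a three-dimensional Bessel process started at $\beta$. Let $\hat M$ be independent of it, with unchanged law, and set $M=e^{-2\tilde V}\hat M$. Then, for $F\ge0$,
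$$\mathbb E\int F(x,M)\,Z^\beta(dx)=\beta\int E^\beta[F(x,M)]\,dx.\tag{3.6}$$

To see this, suppose first that $F$ depends on $M$ only outside $B(x,e^{-s})$. Condition on $\mathcal F_s$ and use the finite range of dependence. The left side becomes $\int\mathbb E[\Phi_s^\beta(x)F(x,M)]\,dx$. The weight $\Phi^\beta_s(x)/\beta$ depends only on $V$. By Girsanov's theorem and Doob's transform, it turns $\beta+V$ into the Bessel process up to time $s$. A monotone class argument gives the general case, since $M$ has no atoms.

**Lemma 3.1.** *Almost surely, the restriction of $M$ to every bounded set is sparse.*

*Proof.* Fix $\beta,b,\mathbf j$. The increments of the Bessel process are dominated by those of a three-dimensional Brownian motion. So $E^\beta e^{|V_u-V_t|}\le Ce^{3|u-t|/4}$. By (3.4) and (3.5), $E^\beta[e^{V_t}M(A_t^*(x))^{1/2}]\le C$. Hence
$$P^\beta\big(M(A_t^*(x))\ge t^{-b},\ V_t>b'\log t\big)\le Ct^{b/2-b'}.$$
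For large $b'$, the sum of these probabilities over $t\ge T$ is at most $CT^{-|\mathbf j|}$.

Outside these exceptional events, $x\in\mathcal A_M(T,b,\mathbf j)$ forces $V_{t_i}\le b'\log t_i$ for some integers $t_i\in[s_i,s_{i+1})$, where $s_i=T^{j_i}$. By the bound on the three-dimensional heat kernel, this has probability at most
$$C\sum_{t_1,\dots,t_p}\ \prod_{i=1}^p(\log t_i)^3(t_i-t_{i-1})^{-3/2},\qquad t_0=0.\tag{3.7}$$

For $t\ge s_i$, let $f_i(t)$ be the sum of $\prod_{l\le i}(t_l-t_{l-1})^{-3/2}$ over $t_1,\dots,t_{i-1}$, with $t_i=t$. We claim that
$$f_i(t)\le C(s_1\cdots s_{i-1})^{-1/2}\,t^{-1}(1+t-s_i)^{-1/2}.$$
This is clear for $i=1$. If it holds for $i$, then $\sum_tf_i(t)\le C(s_1\cdots s_i)^{-1/2}$. Now write
$$f_{i+1}(t)=\sum_{s_i\le u<s_{i+1}}f_i(u)(t-u)^{-3/2}.$$
The terms with $u\le3t/4$ contribute at most $C(s_1\cdots s_i)^{-1/2}t^{-3/2}$. For the other terms, $t\ge2s_i$ gives
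$$f_i(u)\le C(s_1\cdots s_{i-1})^{-1/2}t^{-3/2}\le C(s_1\cdots s_i)^{-1/2}t^{-1},$$
while $\sum_{u<s_{i+1}}(t-u)^{-3/2}\le C(1+t-s_{i+1})^{-1/2}$. This proves the claim.

Consequently (3.7) is at most $C(\log T)^{3p}T^{-|\mathbf j|/2}$. By (3.6), the same bound holds for $\mathbb E\,Z^\beta(B\cap\mathcal A_M(T,b,\mathbf j))$, for any bounded $B$. Apply Markov's inequality and the Borel–Cantelli lemma along dyadic $T$. Then use that $Z^\beta=M$ on $B$ for large $\beta$. ∎

By Theorem 2.1, the function $\Lambda$ of any bounded restriction of $M$ is finite almost everywhere. Since $M$ has full support, $A_0^*(x)$ almost surely contains a set of positive $M$-mass and finite logarithmic energy. Recall that $\hat M=e^{\zeta_t}M^{(t)}$ on $A_t^*(x)$. So there are $c,C$ such that for every $t$, with probability at least $9/10$, some $A\subset A_t^*(x)$ satisfies
$$\hat M(A)\ge c,\qquad\iint_{A\times A}\ell(e^t(y-w))\,\hat M(dy)\hat M(dw)\le C.\tag{3.8}$$

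### 3.3 Transfer to the free field

**Lemma 3.2.**

(a) *Almost surely $\mu$ is sparse.*

(b) *Let $U\subset D$ be a closed disc. The law of $\mu|_U$ is absolutely continuous with respect to the law of $e^fM|_U$, for some random smooth function $f$ independent of $M|_U$.*

*Proof.* Let $Y$ be a smooth centred Gaussian field, independent of $X$, with $Y(0)=0$ and
$$\mathbb E(Y(x)-Y(y))^2=2\int_{-\infty}^0\big(1-k(e^u(x-y))\big)\,du.$$
On test functions of mean zero, $X+Y$ has covariance $-\log|x-y|$. It is therefore a whole-plane GFF modulo constants.

Take an open disc $D'\supset\overline D$. Fix the additive constant by subtracting the average of $X+Y$ against a bump function supported at distance more than $1$ from $D'$. On $D'$ the resulting field is $X+Y'$, where $Y'$ is smooth and independent of $M|_{D'}$. The Markov property of the GFF, used in $D'$ and then in $D$, gives a coupling
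$$X+Y'=h+\mathfrak h+\mathfrak h'\quad\text{on }D.$$
The three terms on the right are independent. The function $\mathfrak h'$ is harmonic in $D'$. The function $\mathfrak h$ is harmonic in $D$, and is centred Gaussian with covariance $G_{D'}-G\ge0$. Part (b) follows from the Cameron–Martin theorem, applied conditionally on $\mathfrak h+\mathfrak h'$.

For (a), the measure $\mu'=e^{2\mathfrak h}\mu$ has bounded density with respect to $M|_D$, so it is sparse. In particular $\mu$ has no atoms.

Condition on $h$, and let $L\subset D$ be compact. By Jensen's inequality, $\mu'(L)\ge\mu(L)$ whenever $\int_L\mathfrak h\,d\mu\ge0$. This has probability at least $1/2$. Since $\mu'(D)<\infty$ almost surely, we get $\mu(D)<\infty$.

Let $x\in\mathcal A:=\mathcal A_\mu(T,b,\mathbf j)$. Choose compact sets $L_i\subset D\cap A^*_{t_i}(x)$ with $\mu(L_i)\ge t_i^{-b-1}$. The centred Gaussian variables $\mathfrak h(x)$ and $\int_{L_i}\mathfrak h\,d\mu$, $i\le p$, have nonnegative covariances. By Slepian's inequality they are all nonnegative with probability at least $c=2^{-p-1}$. In that case $\mathfrak h(x)\ge0$ and $x\in\mathcal A':=\mathcal A_{\mu'}(T,b+1,\mathbf j)$.

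The $\mu$-proportion of points of $\mathcal A$ with these two properties thus has mean at least $c$. So $\mu'(\mathcal A')\ge\frac c2\mu(\mathcal A)$ with conditional probability at least $c/2$.

Suppose $\mu$ violated (2.1) for infinitely many $T$. By the reverse Fatou lemma, with conditional probability at least $c/2$ the measure $\mu'$ would violate it infinitely often, with parameters $b+1$ and $\varepsilon/2$. This proves (a). ∎

**Corollary 3.3.** *Almost surely $H$ is injective, $K_\mu=\pi H^{-1}$, and $H$ has no absolutely continuous spectrum.*

*Proof.* An element of $H_0^1(D)$ with zero gradient vanishes, so $H$ is injective.

Let $f\ge0$ lie in the domain of $K_\mu$. Then $f\mu$ has finite Green energy. By [FOT, §2.2], its potential $K_\mu f$ is a quasi-continuous element of $H^1_0(D)$, and
$$\int\nabla K_\mu f\cdot\nabla v\,dx=2\pi\int fv\,d\mu$$
for every quasi-continuous $v\in H_0^1(D)$. Thus $HK_\mu f=\pi f$.

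The self-adjoint operators $\pi H^{-1}$ and $K_\mu$ therefore agree on a core of $K_\mu$, so they are equal. The last assertion follows from Theorem 2.1. ∎

## 4. Resonators

Fix a closed disc $U\subset D$ and $\lambda>0$. Constants in this section may depend on $D$, $U$ and $\lambda$.

**Definition.** A sparse measure $\nu$ has a *$(\lambda,n)$-resonator at $z$* if there is $\psi\in L^2(\nu)$, supported in a disc of radius $2e^{-3n}$ contained in $B(z,e^{-n})$, such that
$$\int\psi\,d\nu=1,\qquad\|\psi\|_{L^2(\nu)}\le n^3,\qquad\int_{B(z,2e^{-n})}|\psi-\lambda K_\nu\psi|^2\,d\nu\le1.\tag{4.1}$$

This property depends only on the restriction of $\nu$ to $B(z,2e^{-n})$.

### 4.1 Tuning

The next lemma tunes a cluster of mass by multiplying it by a constant. It requires no information about the fine structure of the cluster's own spectrum.

**Lemma 4.1.** *For each $\Theta\ge1$ there are $c,C>0$ such that the following holds for large $n$. Let $\sigma$ be a sparse measure on $B(z,e^{-n})$, where $z\in U$. Suppose that for some set $A$,*
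$$\sigma(D)\le\frac\Theta n,\qquad\sigma(A)\ge\frac1{\Theta n},\qquad\iint_{A\times A}G\,d\sigma\,d\sigma\le\frac\Theta n .$$
*Then there is a set $I\subset[-C,C]$ of Lebesgue measure at least $cn^{-1/2}$ such that, for each $s\in I$, some $\psi$ satisfies*
$$\int\psi\,d\sigma=1,\qquad\|\psi\|_{L^2(\sigma)}\le n^2,\qquad\|e^{-s}\psi-\lambda K_\sigma\psi\|_{L^2(e^s\sigma)}\le\tfrac12 .$$

*Proof.* Let $P(\cdot)$ be the spectral projections of $K_\sigma$, and put $\rho(\cdot)=\|P(\cdot)1\|^2$.

There is $\chi\in C_c^\infty(D)$ equal to $1$ on $B(z,e^{-n})$ with $\int|\nabla\chi|^2\le C/n$. The Cauchy–Schwarz inequality in $H_0^1(D)$ gives
$$\Big|\int f\,d\sigma\Big|^2=\Big|\int\chi f\,d\sigma\Big|^2\le\frac Cn\langle f,K_\sigma f\rangle.$$
This holds first on the core from Theorem 2.1, and then on the whole domain. Hence $K_\sigma\ge0$. Taking $f=P([0,\kappa])1$ gives $\rho([0,\kappa])\le C\kappa/n$.

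Approximating $1_A$ from below by elements of the core gives $\|K_\sigma^{1/2}1_A\|^2\le\Theta/n$. So $\|P((1/\kappa,\infty))1_A\|^2\le\kappa\Theta/n$. Splitting $\langle1,1_A\rangle$ into three spectral ranges, we get
$$\frac1{\Theta n}\le\langle1,1_A\rangle\le\sqrt{\frac\Theta n}\left(\sqrt{\frac{C\kappa}n}+\sqrt{\rho((\kappa,1/\kappa])}+\sqrt{\frac{\kappa\Theta}n}\right).$$
For a small fixed $\kappa$ this yields $\rho((\kappa,1/\kappa])\ge c/n$.

Let $\rho'$ be the image of $\rho|_{(\kappa,1/\kappa]}$ under $\xi\mapsto-\log(\lambda\xi)$. It is supported in a fixed bounded interval. Let $N\ge1$ be a constant to be chosen. Call a half-open dyadic interval $L$ *heavy* if
$$|L|\ge n^{-2}\quad\text{and}\quad\rho'(L)\ge N^2|L|^2.$$
Heavy intervals have length at most $\sqrt{\Theta/n}$. Let $I$ be their union.

Considering the dyadic intervals with length in $[n^{-2},2n^{-2})$ shows that $\rho'(\mathbb R\setminus I)\le CN^2n^{-2}$. A maximal heavy interval satisfies $\rho'(L)<4N^2|L|^2$, because its parent is not heavy. Summing over the maximal heavy intervals, for large $n$,
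$$|I|^2\ge\sum|L|^2\ge\frac{\rho'(I)}{4N^2}\ge\frac{c}{8N^2n}.$$

Let $s$ lie in a heavy interval $L$. Let $P_L$ be the spectral projection onto the part of $(\kappa,1/\kappa]$ mapped into $L$, and set $\psi=P_L1/\rho'(L)$. Then $\int\psi\,d\sigma=1$ and
$$\|\psi\|=\rho'(L)^{-1/2}\le\frac1{N|L|}\le n^2.$$
Finally, $\|(e^{-s}-\lambda K_\sigma)\psi\|\le C|L|\,\|\psi\|\le C/N$, with $C$ independent of $N$. Choose $N$ large. ∎

### 4.2 One square

Let $Q=[-\frac12,\frac12)^2$. Call $g\in C^1(B(0,3))$ *$(m,n)$-regular* if $|\nabla g|\le m$ and $g(0)=-2v$ with $\sqrt n/m\le v\le m\sqrt n$.

**Lemma 4.2.** *For each $m\ge1$ there are $c,C>0$ such that the following holds for large $n$. Let $z\in U$ and let $g$ be $(m,n)$-regular. Let $\nu$ be the image of $e^gM|_{B(0,2)}$ under $y\mapsto z+e^{-n}y$. Let $\mathcal R$ be the event that $\nu$ has total mass at most $C/n$ and has a $(\lambda,n)$-resonator at $z$. Then, with truncation level $\beta=n$,*
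$$\mathbb E[Z^{n}(Q)\,1_{\mathcal R}]\ge cn^{-1/2}.$$

*Proof.* We work in the coordinate $y\in B(0,2)$. In this coordinate the Green function satisfies $G(y,w)\le C(n+\ell(y-w))$.

*Step 1: path decomposition.* Williams' decomposition [RY, Theorem VI.3.11] states that $\beta P^\beta=\int_0^\beta P_a\,da$. Under $P_a$, the path $V$ is a Brownian motion until it hits $-a$. Afterwards it is $-a$ plus an independent three-dimensional Bessel process started at $0$. By (3.6),
$$\mathbb E[Z^n(Q)1_{\mathcal R}]=\int_Qdx\int_0^nP_a(\mathcal R)\,da .$$

Fix $x\in Q$. The annuli $A_t^*(x)$, $t\ge0$, cover $B(0,2)\setminus\{x\}$. Write
$$b=V_n,\qquad W_t=V_t-\tfrac tnb\quad(t\le n),\qquad V'_t=V_{n+t}-b,\qquad a'=a+b.$$
Restrict to the range
$$|b|\le v/8,\qquad\sup|W|\le v/8,\qquad a'\in[15v/16,v].$$
In this range $v/4<a<n$, and $V$ does not reach $-a$ by time $n$.

By the Markov property, $P_a\,da$ has the following description there. The pair $(b,a')$ has density $(2\pi n)^{-1/2}e^{-b^2/2n}\ge cn^{-1/2}$. Given this pair, $W$ is a Brownian bridge, $V'$ has law $P_{a'}$, and $W,V',\hat M$ are independent.

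The range of $a'$ has length at least $c\sqrt n$. So it suffices to prove the following for almost every $(x,a')$.

> With probability at least $c$ over $(W,V',\hat M)$, we have $\sup|W|\le v/8$, and the set of $b\in[-v/8,v/8]$ for which $\mathcal R$ occurs has measure at least $cn^{-1/2}$.

*Step 2: a good path.* Let $\tau$ be the time at which $V'$ hits $-a'$. By Brownian scaling, the event
$$\sup|W|\le v/8,\qquad\min_{[0,n]}V'\ge-v/4,\qquad n<\tau\le2n\tag{4.2}$$
has probability at least some $c_0=c_0(m)>0$.

Seen forwards from $\tau$, the path $V'+a'$ is a Bessel process started at $0$. Seen backwards from $\tau$, it is such a process stopped at its last visit to $a'$ [RY, Corollary VII.4.6]. Therefore
$$\int_0^\infty e^{-(V'_u+a')}\,du+\int_0^{\tau+5}(V'_u+a')\,e^{u-\tau}\,du\tag{4.3}$$
has expectation bounded by an absolute constant. With probability at least $c_0/2$, (4.2) holds and (4.3) is at most $C$. Fix such a pair $(W,V')$.

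*Step 3: a cluster at the end of a long neck.* Let $\nu_b=e^{g-2\tilde V}\hat M|_{B(0,2)}$ be the measure obtained with endpoint $b$. Then
$$\nu_b=e^{-2b\theta}\nu_0,\qquad\theta(y)=\frac1n\int_0^nk(e^u(y-x))\,du\in[0,1].\tag{4.4}$$
On $B(x,2e^{-2n})$ we have $1-\theta\le Ce^{-n}$.

Put $\mathsf m=e^{2a'-2v}\le1$. We claim that, with probability at least $1/2$ over $\hat M$, the following hold:

1. $\nu_0(B(0,2))\le C\mathsf m$.
2. $\nu_0\{y:|y-x|>e^{-2n}\}\le e^{-v}$.
3. Some $A\subset B(x,e^{-2n})$ has $\nu_0(A)\ge c\mathsf m$ and $\iint_{A\times A}G\,d\nu_0\,d\nu_0\le Cn\mathsf m^2$.

We show that each has probability at least $9/10$. In these estimates $V$ is the path with $b=0$.

For the first, sum (3.5) over $t$, and use (3.4) and the bound on (4.3):
$$E\big[\nu_0(B(0,2))^{1/2}\big]\le Ce^{-v}\Big(1+\int_0^\infty e^{-V_u}du\Big)\le Ce^{-v}\big(ne^{v/8}+e^{a'}\big)\le C\mathsf m^{1/2}.$$

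For the second, note that $\pi_y$ is supported on $[0,2n]$ when $|y-x|>e^{-2n}$. So $\tilde V(y)\ge-v/4$ there. By (3.4), with probability at least $9/10$ this region has $\hat M$-mass at most $Cn^2$. Its $\nu_0$-mass is then at most $Cn^2e^{-3v/2}\le e^{-v}$.

For the third, take $t=\lceil n+\tau\rceil+1$, so that $2n+1\le t\le3n+2$. By (3.3) and the bound on (4.3), we have $0\le\tilde V+a'\le C$ on $A_t^*(x)$. The times $u\le n$ contribute only $O(ve^{-n})$ to this bound. So $\nu_0$ is comparable to $\mathsf m\hat M$ on this annulus. Now apply (3.8), using $G(y,w)\le Cn\,\ell(e^t(y-w))$.

*Step 4: separating the cluster from the neck.* Choose $r$ uniformly in $[e^{-2n},2e^{-2n}]$ and let $B=B(x,r)$. The probability that $y\in B$ and $w\notin B$ is at most
$$\min(1,e^{2n}|y-w|)\,1\{|w-x|>e^{-2n}\}.$$
Also $\min(1,e^{2n}|y-w|)\,G(y,w)^2\le Cn^2$. By properties 1 and 2, we can fix $r$ such that $\iint_{B\times B^c}G^2\,d\nu_0\,d\nu_0\le Cn^2e^{-v}$. By (4.4),
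$$\iint_{B\times B^c}G^2\,d\nu_b\,d\nu_b\le Cn^2e^{-v/2}\qquad\text{for all }|b|\le v/8.\tag{4.5}$$

*Step 5: tuning.* By Lemma 3.1 and (3.1), the measure $\nu$ is almost surely sparse. By (3.6) and (4.4), so is $\nu_0$, viewed as a measure on $D$, for almost every value of the parameters. Properties 1 and 3 show that Lemma 4.1 applies to $\sigma=\nu_0|_B/(n\mathsf m)$.

For $s\in I$ put
$$b=a'-v+\tfrac12(\log n-s).$$
For large $n$ these values lie in $[-v/8,v/8]$. They form a set of measure at least $cn^{-1/2}$.

For such $b$, we have $\nu_b=e^{s+\zeta}\sigma$ on $B$, with $|\zeta|\le Cne^{-n}$. Take $\psi$ from Lemma 4.1 and put $\psi_b=e^{-s-\zeta}\psi1_B$. Then $\psi_b\nu_b=\psi\sigma$, so $\int\psi_b\,d\nu_b=1$ and $K_{\nu_b}\psi_b=K_\sigma\psi$. Also $\|\psi_b\|_{L^2(\nu_b)}\le Cn^2$.

On $B$, the $L^2(\nu_b)$ norm of $\psi_b-\lambda K_{\nu_b}\psi_b$ is at most $\frac12+o(1)$. Off $B$ it is at most $Cn^3e^{-v/4}=o(1)$, by (4.5). The total mass of $\nu_b$ is at most $C/n+e^{-3v/4}$. Hence $\mathcal R$ occurs. ∎

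### 4.3 Infinitely many resonators

Let $O$ be an open disc whose closure lies in the interior of $U$, and let $R\in\mathbb N$. For a sparse measure $\nu$ on $U$, put
$$\Gamma=\{x\in O:\Lambda_\nu(x)\le R\}.$$
Let $\mathcal T_n$ be the event that, for some $z\in e^{-n}\mathbb Z^2$ within distance $e^{-n}$ of $O$, the measure $\nu$ has a $(\lambda,n)$-resonator at $z$ and
$$\int_{|y-z|>2e^{-n}}\ell(y-z)^2\,\nu(dy)\le5R.\tag{4.6}$$

**Proposition 4.3.** *Let $\nu=\mu|_U$. Almost surely, if $\nu(\Gamma)>0$ then $\mathcal T_n$ occurs for infinitely many $n$.*

*Proof.* By Lemma 3.2(b), we may instead take $\nu=e^fM|_U$ with $f$ smooth and deterministic.

Consider the points $z\in e^{-n}\mathbb Z^2$ whose square $Q_z=z+e^{-n}Q$ meets $O$. By (3.1), near $z$ the measure $\nu$ is the image of $e^{g_z}M_z$. Here $M_z$ is a copy of $M$ independent of $\mathcal F_n$, and
$$g_z(y)=(f-2V_n)(z+e^{-n}y).$$
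Write $g_z(0)=-2v_z$, and let $Z_z^\beta$ be the truncations of $M_z$. Define the events
$$\mathcal N_z=\Big\{\int_{|y-z|>3e^{-n}}\ell(y-z)^2\,\nu(dy)\le4R\Big\},$$
$$\mathcal I_z=\Big\{\nu\{y:2e^{-n}<|y-z|\le3e^{-n}\}\le n^{-3}\Big\}.$$
For large $n$, together they imply (4.6).

Fix $m$. Call $z$ *regular* if $g_z$ is $(m,n)$-regular. Call it *eligible* if in addition $q_z:=\mathbb P(\mathcal N_z\mid\mathcal F_n)\ge1/m$. Put
$$\Sigma_n=\sqrt n\sum_{z\text{ eligible}}e^{-2v_z}.$$

*Step 1: a second moment bound.* We show that, for large $n$,
$$\mathbb P(\mathcal T_n\mid\mathcal F_n)\ge c_m\min(1,\Sigma_n).\tag{4.7}$$
In this step all expectations are conditional on $\mathcal F_n$.

For eligible $z$, let $\mathcal R_z$ be the event of Lemma 4.2, and set
$$\xi_z=ne^{-2v_z}Z_z^n(Q)\,1_{\mathcal R_z}.$$
Since $Z^n_z\le M_z$, the mass bound in $\mathcal R_z$ gives $\xi_z\le C$. Lemma 4.2 gives $\mathbb E\xi_z\ge c\sqrt n\,e^{-2v_z}$.

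By the finite range of dependence, $\xi_z$ is independent of $\mathcal N_z$. It is also independent of $\xi_{z'}$ whenever $|z-z'|\ge5e^{-n}$.

The variable $Z_z^n(Q)$ has mean $n$ and is independent of $\mathcal I_z$. The moment of order $1/2$ gives $\mathbb P(\mathcal I_z^c)\le Cn^{3/2}e^{-v_z}$. Hence, uniformly in eligible $z$,
$$\mathbb E[\xi_z1_{\mathcal I_z^c}]\le Cn^{7/2}e^{-3v_z}=o(\mathbb E\xi_z).$$

Sum over eligible $z$, and put $S=\sum\mathbb E\xi_z\ge c\Sigma_n$ and $\Xi=\sum\xi_z1_{\mathcal I_z\cap\mathcal N_z}$. Then
$$\mathbb E\,\Xi\ge\frac S{2m},\qquad\mathbb E\,\Xi^2\le CS+S^2.$$
Since $\Xi>0$ implies $\mathcal T_n$, the Cauchy–Schwarz inequality gives (4.7).

*Step 2: there are enough eligible squares.* Fix $\beta$. We show that
$$\mathbb E[Z^\beta(\Gamma)\mid\mathcal F_n]\le C_{m,\beta}\,\Sigma_n+\mathrm{Err}_{n,m},\qquad\lim_{m\to\infty}\limsup_{n\to\infty}\mathbb E\,\mathrm{Err}_{n,m}=0,\tag{4.8}$$
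with $\mathrm{Err}_{n,m}\ge0$.

If $x\in Q_z$ and $|y-z|>3e^{-n}$, then $\ell(y-z)\le2\ell(y-x)$. So $\mathcal N_z$ occurs whenever $Q_z$ meets $\Gamma$. Given $\mathcal F_n$, the event $\mathcal N_z$ is independent of $Z^\beta(Q_z)$. Therefore
$$\mathbb E[Z^\beta(\Gamma)\mid\mathcal F_n]\le\sum_zq_z\,Z_n^\beta(Q_z).$$

For regular $z$ we have $Z_n^\beta(Q_z)\le C_{m,\beta}\sqrt n\,e^{-2v_z}$. This bounds the eligible terms by $C_{m,\beta}\Sigma_n$. The terms that are regular but not eligible have total expectation at most $\beta|U|/m$.

For the irregular terms, let $z(x)$ be the centre of the square containing $x$. Their total expectation is at most
$$\int_U\mathbb E\big[\Phi_n^\beta(x)\,1\{z(x)\text{ is not regular}\}\big]\,dx.$$
Under the weight $\Phi_n^\beta(x)/\beta$, the process $\beta+V(x)$ is a Bessel process up to time $n$. So $V_n(x)/\sqrt n$ converges in law to a strictly positive variable. It remains to check that the supremum in (3.2), with $t=n$, stays tight under this weight.

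Write
$$V_n(y)=\int_0^nk(e^u(y-x))\,dV_u(x)+\hat V_n(y),$$
where $\hat V_n$ is independent of $V(x)$. Integration by parts bounds $e^{-n}$ times the gradient of the first term by
$$C\int|V_u(x)-V_n(x)|\,\varpi_n(du).$$
This is tight both with and without the weight. Together with (3.2), this shows that $\sup_{B(x,10e^{-n})}e^{-n}|\nabla\hat V_n|$ is tight without the weight. The weight does not change its law. All these bounds are uniform in $x$, so (4.8) follows.

*Step 3: conclusion.* Let $\mathcal B$ be the event that only finitely many $\mathcal T_n$ occur. Apply Lévy's zero–one law to each of the events $\bigcup_{l\ge l_0}\mathcal T_l$. It shows that $\mathbb P(\mathcal T_n\mid\mathcal F_n)\to0$ almost surely on $\mathcal B$. By (4.7), $\Sigma_n\to0$ on $\mathcal B$, for every $m$.

Martingale convergence, (4.8) and Fatou's lemma now give
$$\mathbb E[Z^\beta(\Gamma)1_{\mathcal B}]\le\liminf_n\mathbb E\,\mathrm{Err}_{n,m}.$$
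Let $m\to\infty$ and then $\beta\to\infty$. We obtain $M(\Gamma)=0$ almost surely on $\mathcal B$. ∎

## 5. Proof of Theorem 1

Write $K=K_\mu=\pi H^{-1}$. Call $\lambda>0$ *resonant for $U$* if the implication in Proposition 4.3 holds for all $R\in\mathbb N$ and all admissible discs $O$ with rational centre and radius.

This property depends only on $\lambda$ and $\mu|_U$. Each fixed $\lambda$ is almost surely resonant. By Fubini's theorem, almost surely the non-resonant values form a Lebesgue-null set.

**Lemma 5.1.** *Suppose $\lambda$ is resonant for $U$. Then $\pi\lambda$ lies in the spectrum of $H$. Moreover, every $u\in\operatorname{dom}H$ with $Hu=\pi\lambda u$ vanishes $\mu$-a.e. in the interior of $U$.*

*Proof.* By Theorem 2.1, $\mu$-a.e. interior point $x$ of $U$ lies in the support of the restriction of $\mu$ to $\{\Lambda_{\mu|_U}\le R\}$, for some $R$. Fix such $x$ and $R$.

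Let the disc $O$ shrink to $x$. We obtain $n_j\to\infty$, points $z_j\to x$ and functions $\psi_j$ satisfying (4.1) and (4.6), all with the same $R$. Let $x_j$ be the centre of the disc of radius $2e^{-3n_j}$ that supports $\psi_j$.

The function $w\mapsto G(w,y)+\log|w-y|$ is harmonic and bounded near $U$, uniformly in $y\in D$. So if $|y-z_j|>2e^{-n_j}$, the gradient of $G(\cdot,y)$ is at most $Ce^{n_j}$ on that small disc. Since $\int\psi_j\,d\mu=1$, for such $y$ we get
$$|K\psi_j(y)-G(x_j,y)|\le Ce^{-2n_j}\|\psi_j\|_{L^1(\mu)}\le Cn_j^3e^{-2n_j}.\tag{5.1}$$

Put $r_j=\psi_j-\lambda K\psi_j$. These functions are bounded in $L^2(\mu)$. On $B(z_j,2e^{-n_j})$ this follows from (4.1). On the rest of $U$ it follows from (5.1) and (4.6). Outside $U$ it follows from (5.1), because $x$ is an interior point. In particular $\psi_j\in\operatorname{dom}K$.

Since $\mu$ has no atoms,
$$\|\psi_j\|_{L^2(\mu)}\ge\mu(B(z_j,e^{-n_j}))^{-1/2}\longrightarrow\infty.$$
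So $1-\lambda K$ is not bounded below, and $\pi\lambda$ lies in the spectrum of $H$.

By (5.1), $r_j\to-\lambda G(x,\cdot)$ pointwise off $x$. Since the sequence is bounded in $L^2(\mu)$, it also converges weakly. If $u=\lambda Ku$, the symmetry of $K$ gives $\int r_ju\,d\mu=0$ for all $j$. Hence
$$\int G(x,y)u(y)\,\mu(dy)=0.$$
This holds for $\mu$-a.e. interior point $x$ of $U$. So $u=\lambda Ku$ vanishes almost everywhere there. ∎

It remains to exclude eigenvalues in the random null set of non-resonant energies.

**Lemma 5.2.** *Fix the measure $\mu$, a function $\phi\in C_c^\infty(D)$ with $0\le\phi\le1$, and a Lebesgue-null set $N\subset(0,\infty)$. Let $H_s=e^{-s\phi}H$, which is self-adjoint on $L^2(e^{s\phi}\mu)$. For almost every $s\in\mathbb R$, every eigenfunction of $H_s$ with eigenvalue in $N$ vanishes $\mu$-a.e. on $\{\phi>0\}$.*

*Proof.* Let $g\in L^2(\mu)$ and $f=\sqrt\phi\,g$. Let $z=E+i\eta$, with $E$ in a compact subset of $(0,\infty)$ and $0<\eta\le E$. Fix $L>0$. On the rectangle $|\operatorname{Re}t|\le L+1$, $0\le\operatorname{Im}t\le1$, we have
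$$\operatorname{Im}(ze^{t\phi})\ge c\,(\eta+\phi\operatorname{Im}t).$$
So $w=(H-ze^{t\phi})^{-1}f$ exists, and $F(t)=\int\bar fw\,d\mu$ is holomorphic near the rectangle. Moreover,
$$c\,(\operatorname{Im}t)\,\|\sqrt\phi\,w\|^2\le\operatorname{Im}F(t)\le|F(t)|\le\|g\|\,\|\sqrt\phi\,w\|.$$
Hence $\operatorname{Im}F\ge0$ and $|F(i/2)|\le C$, uniformly in $z$.

The Poisson kernel of the rectangle at the point $i/2$ is bounded below on $[-L,L]$. Therefore
$$\int_{-L}^L\operatorname{Im}F(s)\,ds\le C,\quad\text{uniformly in }z.$$

For real $s$, let $\rho_s$ be the spectral measure of $H_s$ for the vector $e^{-s\phi}f$. Then $F(s)=\int(\xi-z)^{-1}\rho_s(d\xi)$. So the measure $\int_{-L}^L\rho_s\,ds$ has a locally bounded density on $(0,\infty)$. It follows that $\rho_s(N)=0$ for almost every $s$.

For such $s$, any eigenfunction $u$ with eigenvalue in $N$ is orthogonal to $e^{-s\phi}f$ in $L^2(e^{s\phi}\mu)$. This means $\int\sqrt\phi\,\bar g\,u\,d\mu=0$. Now let $g$ range over a countable dense set. ∎

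*Proof of Theorem 1.* Part 2 is Corollary 3.3.

For part 1, fix $U$. Almost surely every positive rational $\lambda$ is resonant for $U$. By Lemma 5.1 the spectrum is dense in $[0,\infty)$. It is also closed and contained in $[0,\infty)$.

For part 3, recall that $0$ is not an eigenvalue. Let $U_1,U_2\subset D$ be disjoint closed discs with rational centres and radii. Let $\mathcal E$ be the set of fields for which some eigenfunction is nonzero on a set of positive Liouville measure in the interior of $U_1$, and also on such a set in the interior of $U_2$.

Choose $\phi$ as in Lemma 5.2, positive exactly on the interior of $U_2$. The field $h+s\phi/2$ has Liouville measure $e^{s\phi}\mu$ and operator $H_s$. Its measure on $U_1$ does not depend on $s$. Hence the null set
$$N=\{\pi\lambda:\lambda\text{ is not resonant for }U_1\}$$
does not depend on $s$ either.

By Lemma 5.1, eigenfunctions of $H_s$ with eigenvalue outside $N$ vanish in the interior of $U_1$. By Lemma 5.2, for almost every $s$, those with eigenvalue in $N$ vanish in the interior of $U_2$. So almost surely $h+s\phi/2\notin\mathcal E$ for almost every $s$.

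By Fubini's theorem there is a deterministic $s$ with $\mathbb P(h+s\phi/2\in\mathcal E)=0$. The Cameron–Martin theorem then gives $\mathbb P(h\in\mathcal E)=0$.

Since $\mu$ has no atoms, a nonzero eigenfunction would place $h$ in $\mathcal E$ for one of the countably many pairs $(U_1,U_2)$. So almost surely there is no eigenfunction. ∎

*Proof of Corollary 2.* Take $\Gamma_R=\{x\in D:\Lambda_\mu(x)\le R\}$. Then $\mu(D\setminus\Gamma_R)\to0$ by Theorem 2.1. The operator $1_{\Gamma_R}G1_D$ is Hilbert–Schmidt. So for every $L>1$, the operator
$$1_{\Gamma_R}1_{[1/L,L]}(H)=\pi^{-1}(1_{\Gamma_R}G1_D)\,H1_{[1/L,L]}(H)$$
is compact.

The RAGE theorem [RS, Theorem XI.115] states that if $H$ has no eigenvalues and $A$ is compact, then the time average of $\|Ae^{-itH}u\|^2$ tends to $0$. This proves the claim for $u$ in the range of $1_{[1/L,L]}(H)$. The union of these ranges is dense in $L^2(\mu)$, so the claim holds for all $u$. ∎
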